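# The Singer conjecture for Kähler manifolds with linear or good fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\ell^2$-Betti numbers of a compact aspherical Kähler manifold vanish outside the middle degree if its fundamental group is linear over some field. We prove the same if the group is residually finite and good in the sense of Serre. The main tool is a monotonicity formula for $L^2$ harmonic forms under a change of Kähler potential.

## 1. Introduction

Davis, Januszkiewicz and Leary [DJL] showed that the $\ell^2$-cohomology of an essential hyperplane complement is concentrated in the middle degree. The central problem of this kind is the **Singer conjecture**: the same concentration holds for the universal cover of every closed aspherical manifold. It implies the Hopf–Thurston conjecture, that $(-1)^n\chi\ge 0$ in dimension $2n$.

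Throughout, $(X,\omega)$ is a compact connected Kähler manifold of complex dimension $n\geq 1$, with fundamental group $G$ and universal cover $\widetilde X$. Covers are connected, and forms on $X$ are identified with their pullbacks. By [Do], $b_k^{(2)}(\widetilde X)=0$ if and only if $\widetilde X$ has no nonzero $L^2$ harmonic $k$-form.

### Previous results

Concentration in degree $n$ is known in the following cases.

- The form $\omega$ has a primitive on $\widetilde X$ that is bounded (Gromov [Gr]) or of linear growth (Cao–Xavier [CX], Jost–Zuo [JZ]; see also McNeal [Mc]). Eyssidieux [E1] adapted Gromov's method to variations of Hodge structure.
- $X$ is aspherical with finite Albanese map (Llosa Isenrich–Py [LP]), or projective with semismall Albanese map and residually finite $G$ (Di Cerbo–Lombardi [DL]).
- $X$ is aspherical and $n\le2$ (see [LP]). A recent preprint [OA] treats all closed aspherical manifolds of real dimension four.

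For general linear groups, the strongest results I know are due to Deng and Wang, following [JZ] and [AW]. For $X$ projective and aspherical with $G$ linear, they prove $(-1)^n\chi(X)\ge0$ [DW1]. In characteristic zero they also prove that $L^2$ harmonic forms of type $(p,0)$ vanish for $p<n$ [DW2]. Their theorems hold under largeness hypotheses weaker than asphericity, and [DW1] covers perverse sheaves. They do not give vanishing for general types $(p,q)$, which is what the Singer conjecture requires.

### New results

**Theorem A.** *Let $X$ be a compact aspherical Kähler manifold of complex dimension $n$. Assume one of the following.*

*(a) $G$ has a finite-dimensional representation, over any field, with amenable kernel. For example, $G$ is linear.*

*(b) $G$ is residually finite and good in the sense of Serre.*

*Then $b^{(2)}_k(\widetilde X)=0$ for all $k\ne n$.*

Atiyah's $L^2$ index theorem [At] then identifies $(-1)^{n-p}\chi(X,\Omega_X^p)$ with the $L^2$ Hodge number $h^{p,n-p}_{(2)}$. Hence, under (a) or (b),
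$$(-1)^{n-p}\chi(X,\Omega^p_X)\ge0\quad\text{for all }p,\qquad (-1)^n\chi(X)\ge|\operatorname{sign}(X)|.$$
The first inequalities were conjectured for aspherical Kähler manifolds in [AMW]. We do not settle the Kähler case of the Singer conjecture for arbitrary $G$.

Part (a) follows from the next two theorems, neither of which assumes asphericity.

**Theorem B.** *Let $M$ be a cover of $X$. Suppose there is a locally Lipschitz function $f:M\to[1,\infty)$ and a constant $C$ such that*
$$dd^cf\ge\omega\ \text{ as currents},\qquad |df|^2\le Cf\ \text{ almost everywhere}.\tag{1}$$
*Then $M$ has no nonzero $L^2$ harmonic $k$-form for $k\neq n$.*

The point is that no upper bound on $dd^cf$ is assumed. When $dd^cf=\omega$, this is the known linear-growth theorem. With only the inequality, the usual Stokes argument produces an integrand that has a sign on $(p,0)$-forms but not on forms of mixed type. In our application $f$ is essentially a squared distance in a symmetric space or a building. Its complex Hessian can be unbounded, and can even have a singular part.

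**Theorem C.** *Let $\rho$ be a semisimple representation of $G$ over an algebraically closed field, and put $X_\rho=\widetilde X/\ker\rho$. If $\omega$ is exact on $X_\rho$, or if $X_\rho$ is Stein, then every cover of $X_\rho$ carries a function satisfying (1).*

A representation is *large* if it has infinite image on the fundamental group of the normalization of every positive-dimensional irreducible subvariety.

**Corollary D.** *If $X$ is projective and $G$ has a large semisimple complex representation, then $b_k^{(2)}(\widetilde X)=0$ for $k\ne n$.*

Part (b) of Theorem A follows from an independent estimate.

**Theorem E.** *For every compact Kähler manifold $X$ there are a class $c\in H^2(X;\mathbb Z)$ and a constant $C$ with the following property. If $c$ becomes divisible by $m\geq2$ on a finite cover $X'\to X$, then*
$$b_k(X')\le C\,\frac{\deg(X'/X)}{\log m}\qquad\text{for all }k\ne n.$$

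## 2. A monotonicity formula

Put $d^c=i(\bar\partial-\partial)$. For a real function $g$ we have $(dg\wedge d^cg)(v,Jv)=dg(v)^2+dg(Jv)^2$, so $0\le dg\wedge d^cg\le|dg|^2\omega$.

We use three standard facts (see [De, Chapters VI and VIII]). Let $\Lambda$ be the adjoint of $\omega\wedge\cdot$. First, the Kähler identities read
$$[\Lambda,d]=-d^{c*},\qquad[\Lambda,d^c]=d^*.\tag{2}$$

Second, on a complete Kähler manifold, a smooth form $\gamma$ with $\gamma,\Delta\gamma\in L^2$ satisfies
$$\langle\Delta\gamma,\gamma\rangle=\|d\gamma\|^2+\|d^*\gamma\|^2=\|d^c\gamma\|^2+\|d^{c*}\gamma\|^2.\tag{3}$$
In particular, $L^2$ harmonic forms are killed by $d,d^*,d^c,d^{c*}$. They are also preserved by $\Lambda$.

Third, let $\xi$ be a real $(1,1)$-form with eigenvalues $s_1,\dots,s_n$ relative to $\omega$. In a diagonalizing coframe,
$$[\Lambda,\xi]\,dz_I\wedge d\bar z_J=\Big(\sum_{j=1}^n s_j-\sum_{j\in I}s_j-\sum_{j\in J}s_j\Big)dz_I\wedge d\bar z_J.\tag{4}$$
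Thus $[\Lambda,\omega]=n-k$ on $k$-forms. If $\xi\ge0$, the pointwise operator norm of $[\Lambda,\xi]$ is at most $\operatorname{tr}_\omega\xi=\sum s_j$.

**Proposition 1.** *Let $(M,\omega_0)$ be a complete Kähler manifold of dimension $n$, and let $\alpha_0$ be an $L^2$ harmonic $k$-form of norm one. Let $\psi$ be a smooth real function, equal to a constant outside a compact set, with $\omega_1=\omega_0+dd^c\psi>0$. Then there is a probability measure $\mu$ on $M$ such that*
$$\int\psi\,d\mu\le\int\psi\,|\alpha_0|^2\,dV_0,\qquad \int\operatorname{tr}_{\omega_1}\omega_0\;d\mu\ge|n-k|.$$

*Proof.* Subtracting a constant, we may assume that $\psi$ has compact support. Put $\xi=dd^c\psi$ and $\omega_t=\omega_0+t\xi$ for $0\le t\le1$. These complete Kähler metrics agree outside a compact set. So the space of $L^2$ forms, and the closure $\mathcal B$ in it of $d(C_c^\infty)$, do not depend on $t$.

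Let $\alpha_t$ be the unique element of $\alpha_0+\mathcal B$ orthogonal to $\mathcal B$ for $\omega_t$. It is weakly closed and coclosed, hence smooth and $\omega_t$-harmonic. It depends smoothly on $t$ in $L^2$. Indeed, write $\langle a,b\rangle_t=\langle H_ta,b\rangle_0$, and let $P$ be the $\omega_0$-orthogonal projection onto $\mathcal B$. Then
$$\alpha_t=\alpha_0-(PH_t|_{\mathcal B})^{-1}PH_t\alpha_0.$$
Set $\mu_t=|\alpha_t|_t^2\,dV_t$. We will take $\mu=\mu_1$.

Let $Q=[\Lambda_t,\xi]$. The coefficient in (4) is the logarithmic $t$-derivative of $|dz_I\wedge d\bar z_J|^2_t\,dV_t$. Hence, pointwise and for fixed forms $a,b$,
$$\tfrac{d}{dt}\big((a,b)_t\,dV_t\big)=(Qa,b)_t\,dV_t.$$
Now fix $t$ and drop it from the notation. Differentiating the conditions that define $\alpha_t$ gives
$$\dot\alpha\in\mathcal B,\qquad\langle\dot\alpha,b\rangle=-\langle Q\alpha,b\rangle\quad\text{for all }b\in\mathcal B.\tag{5}$$

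Put $\beta=\psi\alpha$, a smooth compactly supported form. Both $\alpha$ and $\Lambda\alpha$ are killed by $d$ and $d^c$. So $\xi\wedge\alpha=dd^c\beta$ and $\xi\wedge\Lambda\alpha=dd^c\Lambda\beta$. By (2),
$$Q\alpha=[\Lambda,dd^c]\beta=dd^*\beta-d^{c*}d^c\beta.\tag{6}$$
In particular,
$$\langle Q\alpha,\alpha\rangle=0.\tag{7}$$
Since also $\langle\dot\alpha,\alpha\rangle=0$, the norm $\|\alpha_t\|_t$ is constant. Thus each $\mu_t$ is a probability measure.

Let $\gamma$ be the orthogonal projection of $\beta$ onto $\mathcal B$. Then $d\gamma=0$ and $d^*\gamma=d^*\beta$. So $\gamma$ is smooth, $\Delta\gamma=dd^*\beta\in L^2$, and (3) gives $\|d^c\gamma\|\le\|d^*\beta\|$. By (5),
$$\langle\dot\alpha,\beta\rangle=\langle\dot\alpha,\gamma\rangle=-\langle Q\alpha,\gamma\rangle.$$
Using (6), we obtain
$$\begin{aligned}
\frac d{dt}\int\psi\,d\mu_t&=\langle Q\alpha,\beta\rangle-2\operatorname{Re}\langle Q\alpha,\gamma\rangle\\
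&=\|d^*\beta\|^2-\|d^c\beta\|^2-2\|d^*\beta\|^2+2\operatorname{Re}\langle d^c\beta,d^c\gamma\rangle\\
&\le-\big(\|d^*\beta\|-\|d^c\beta\|\big)^2\le0.
\end{aligned}$$
This proves the first inequality.

For the second, apply (7) at $t=1$, where $\xi=\omega_1-\omega_0$. It gives
$$n-k=\langle[\Lambda_1,\omega_0]\alpha_1,\alpha_1\rangle_1.$$
By (4), the right side has absolute value at most $\int\operatorname{tr}_{\omega_1}\omega_0\,d\mu_1$. ∎

## 3. Proof of Theorem B

We construct a wide potential well $\psi$ on which $\omega+dd^c\psi$ is much larger than $\omega$. The first inequality of Proposition 1 keeps most of $\mu$ inside the well. For $k\ne n$, the second inequality forbids this.

Suppose that $\alpha$ is an $L^2$ harmonic $k$-form of norm one, with $k\ne n$. Choose a smooth nondecreasing function $h:[0,\infty)\to[0,\infty)$ such that

- $h(s)=4ns$ for $s\le1$;
- $h$ equals a constant $H\geq 4n$ for large $s$;
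- $s|h''(s)|\le1/(4C)$ for all $s$.

For example, take $h'(s)=4n\,\kappa(\varepsilon\log s)$, where $\varepsilon$ is small and $\kappa$ decreases smoothly from $1$ on $(-\infty,0]$ to $0$ on $[1,\infty)$.

For $R\geq1$ put $\varphi=R\,h(f/R)$. Then $0\le\varphi\le RH$, and $d\varphi$ is bounded. The chain rule holds for locally Lipschitz plurisubharmonic functions, by mollification. With (1) it gives
$$dd^c\varphi=h'(f/R)\,dd^cf+R^{-1}h''(f/R)\,df\wedge d^cf\ge\big(h'(f/R)-\tfrac14\big)\omega.$$

A cover of a compact manifold has a smooth exhaustion function with bounded gradient and Hessian. So there are compactly supported smooth functions $0\le\chi_j\le1$, eventually equal to $1$ on each compact set, with $d\chi_j\to0$ and $dd^c\chi_j\to0$ uniformly. Put
$$\varphi_j=\chi_j\varphi+(1-\chi_j)RH\ \ge\ \varphi.$$
For fixed $R$ and large $j$,
$$dd^c\varphi_j\ge\big(\chi_jh'(f/R)-\tfrac13\big)\omega.$$

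Richberg's theorem [De, I.5.E] approximates a continuous function uniformly from above by smooth functions, with arbitrarily small loss in a continuous lower bound for $dd^c$. It gives a smooth $\psi_j$, equal to $RH$ outside a compact set, such that
$$\varphi_j\le\psi_j\le\varphi_j+1,\qquad \omega_1:=\omega+dd^c\psi_j\ge\big(\tfrac12+\chi_jh'(f/R)\big)\omega.$$
(To keep the constant value at infinity, take a very close smooth approximation and add a $C^2$-small function equal to $\delta>0$ near $\operatorname{supp}\chi_j$ and to $-\delta$ outside a larger compact set. Then, off $\operatorname{supp}\chi_j$, take the regularized maximum with $RH$.)

At a point where $\psi_j<2nR$, we have $f<R$ and $\chi_j>1/2$. There $\omega_1\ge2n\,\omega$, so $\operatorname{tr}_{\omega_1}\omega\le1/2$. At every other point, $\operatorname{tr}_{\omega_1}\omega\le2n\le\psi_j/R$. Hence
$$\operatorname{tr}_{\omega_1}\omega\le\tfrac12+\psi_j/R\quad\text{on }M.$$
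Proposition 1 now gives
$$1\le|n-k|\le\frac12+\frac1R\int(\varphi_j+1)\,|\alpha|^2\,dV.$$
Letting $j\to\infty$, we get
$$\frac12\le\frac1R+\int h(f/R)\,|\alpha|^2\,dV.$$
The function $h$ is bounded and $h(0)=0$. By dominated convergence the right side tends to $0$ as $R\to\infty$, a contradiction. ∎

## 4. Proof of Theorem C

We build $f$ from harmonic maps, as in the work of Jost–Zuo [JZ] and Eyssidieux [E2]. The main task is to show that finitely many of the associated currents add up to a Kähler class. Our argument for this needs neither projectivity nor characteristic zero.

### 4.1. Harmonic maps

Let $K$ be $\mathbb C$ or a non-archimedean local field. Let $Y$ be the space of Hermitian, respectively ultrametric, norms on $K^N$. Any two such norms have a common orthogonal basis $(e_j)$, and their distance is
$$\Big(\sum_j\log^2\big(\|e_j\|/\|e_j\|'\big)\Big)^{1/2}.$$
Then $Y=Y'\times\mathbb R$ is a proper CAT(0) space, where $Y'$ is the symmetric space or Bruhat–Tits building of $\mathrm{PGL}_N(K)$. The operator norm of $g\in\mathrm{GL}_N(K)$ with respect to $y\in Y$ is at most $e^{d(y,gy)}$. Hence
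$$|\operatorname{tr}g|\le Ne^{d(y,gy)}.\tag{8}$$

Fix a finite symmetric generating set $\Sigma$ of $G$. Let $\tau:G\to\mathrm{GL}_N(K)$ be absolutely irreducible. We use the following known results.

**(H1) Existence.** There is a $\tau$-equivariant energy-minimizing map $u:\widetilde X\to Y$. For the factor $Y'$ this holds because $\tau$ fixes no point at infinity [Co], [GS, §7], [KS2, §2]. For the factor $\mathbb R$ it is Hodge theory.

**(H2) Uniform Lipschitz bound.** For every $y\in Y$,
$$\operatorname{Lip}(u)\le C_X\max_{s\in\Sigma}d(y,\tau(s)y),$$
where $C_X$ depends only on $(X,\omega)$ and $\Sigma$. Indeed, geodesic coning over a triangulation of $X$ gives an equivariant map satisfying such a bound. This bounds the energy of $u$. The interior estimate $\operatorname{Lip}(u)\le C\,E(u)^{1/2}$ of [KS1, Theorem 2.4.6] has a constant independent of the CAT(0) target.

**(H3) Pluriharmonicity.** If $K=\mathbb C$, then $u$ is smooth and pluriharmonic [Sa]. Otherwise there is a closed invariant set $Z\subset\widetilde X$, of Hausdorff codimension at least two, outside which $u$ is locally a pluriharmonic map into an apartment [GS, Theorems 6.4 and 7.3]. We put $Z=\emptyset$ if $K=\mathbb C$.

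Off $Z$, define a $G$-invariant $(1,1)$-form by
$$T_u(v,Jv)=|du(v)|^2+|du(Jv)|^2.$$
It has bounded coefficients, so it defines a positive current on $X$. The next lemma is known (compare [E2, §3] and [DW2, §3]). We recall its proof.

**Lemma 2.** *The current $T_u$ is closed. For $y\in Y$, the function $r=d(u(\cdot),y)$ satisfies*
$$dr\wedge d^cr\le T_u\ \text{ a.e.},\qquad dd^c(r^2)\ge2T_u.$$

*Proof.* The first inequality holds because $d(\cdot,y)$ is 1-Lipschitz.

Off $Z$, we have $T_u=\langle du\wedge d^cu\rangle$, which is closed by pluriharmonicity. The function $d(\cdot,y)^2$ has second derivative at least $2$ along unit-speed geodesics. Composing it with a pluriharmonic map gives the second inequality off $Z$.

Since $Z$ has zero $(2n-1)$-dimensional Hausdorff measure, there are locally smooth cutoffs $0\le\eta_\varepsilon\le1$ that vanish near $Z$ and satisfy $\|1-\eta_\varepsilon\|_{L^1}+\|d\eta_\varepsilon\|_{L^1}\to0$. The forms $T_u$ and $d^c(r^2)$ are locally bounded. Multiplying test forms by $\eta_\varepsilon$ and passing to the limit extends both $dT_u=0$ and $d(d^cr^2)\ge2T_u$ across $Z$. ∎

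### 4.2. A finiteness lemma

Let $A$ be an integral domain generated as a ring by $a_1,\dots,a_m$. By a *place* of $A$ we mean an injective homomorphism $\sigma:A\to K$, where $K$ is $\mathbb C$ with its usual absolute value, or a non-archimedean local field with an absolute value defining its topology. Put
$$\ell(\sigma)=1+\max_j\log^+|\sigma(a_j)|.$$
The next lemma is a form of Northcott's theorem. The use of many places to obtain discreteness for linear groups is familiar from [AS].

**Lemma 3.** *For each $C$, only finitely many $x\in A$ satisfy $|\sigma(x)|\le e^{C\ell(\sigma)}$ for all places $\sigma$.*

*Proof.* By Noether normalization, there is a polynomial ring $B=B_0[t_1,\dots,t_d]\subset\operatorname{Frac}A$ over which every element of $A$ is integral. Here $B_0=\mathbb Z[1/q]$ for some $q\geq1$, or $B_0=\mathbb F_p$. The minimal polynomial $P_x$ of $x\in A$ over $\operatorname{Frac}B$ has coefficients in $B$ and degree at most $[\operatorname{Frac}A:\operatorname{Frac}B]$.

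In characteristic zero, let $K_0$ range over $\mathbb R$ and the fields $\mathbb Q_p$ with $p\mid q$. In characteristic $p$, let $K_0=\mathbb F_p((z))$. A subset of $B_0$ that is bounded in each of these finitely many fields is finite.

The points $w\in K_0^d$ with algebraically independent coordinates are dense, by Baire's theorem. Evaluation at such a point embeds $\operatorname{Frac}B$ in $K_0$. Each root of the evaluated polynomial $P_x$ equals $\sigma(x)$ for some place $\sigma$ extending this embedding. The integral equations for the $a_j$ give $\ell(\sigma)\le C_1\log(2+|w|)$.

So if $x$ satisfies the hypothesis, each coefficient $b\in B$ of $P_x$ satisfies
$$|b(w)|\le(2+|w|)^{C_2},$$
with $C_2$ independent of $x$ and $w$. By continuity this holds on all of $K_0^d$. It follows that $\deg b\le C_2$. The supremum over the unit polydisc is a norm on polynomials of bounded degree, so the coefficients of $b$ are bounded in each $K_0$. Hence only finitely many polynomials $P_x$ occur. ∎

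### 4.3. The joint fibres are compact

Write $\rho=\bigoplus_\nu\rho_\nu$ with each $\rho_\nu$ irreducible. Let $A$ be the ring generated by the entries of the matrices $\rho_\nu(s)$ for $s\in\Sigma$, and use these entries as the generators $a_j$.

By Burnside's theorem there is a finite set $\Gamma\subset G$ such that each $\rho_\nu(\Gamma)$ spans the full matrix algebra. This remains true after applying a place. So every $\sigma\rho_\nu$ is absolutely irreducible.

For each pair $i=(\nu,\sigma)$ choose a harmonic map $u_i$ as in (H1), and put $T_i=T_{u_i}$. These maps descend to $X_\rho$. Applying (H2) to the standard norm gives
$$\operatorname{Lip}(u_i)\le C\ell(\sigma),\tag{9}$$
with $C$ independent of $i$.

**Lemma 4.** *For every $x_0\in X_\rho$, the set*
$$\Phi=\{x\in X_\rho: u_i(x)=u_i(x_0)\text{ for all }i\}$$
*is compact.*

*Proof.* Lift $x_0$ to $\widetilde X$, and choose a compact set $D\subset\widetilde X$ with $GD=\widetilde X$. Suppose $gx$ lies over $\Phi$, where $g\in G$ and $x\in D$. For $b\in\Gamma$ and $i=(\nu,\sigma)$, equivariance and (9) give
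$$d\big(u_i(x_0),u_i(gbx_0)\big)=d\big(u_i(gx),u_i(gbx_0)\big)=d\big(u_i(x),u_i(bx_0)\big)\le C'\ell(\sigma),$$
with $C'$ independent of $g,x,b,i$. By (8) and Lemma 3, the traces $\operatorname{tr}\rho_\nu(gb)$ lie in a fixed finite set.

These traces determine $\rho(g)$, since $\rho_\nu(\Gamma)$ spans the matrix algebra. So the closed set $\Phi$ lies in finitely many translates of the image of $D$. ∎

### 4.4. A Kähler class

Let $T$ be a closed positive $(1,1)$-current on $X$ with bounded coefficients. For any smooth real $(1,1)$-form $\theta$ in its class, we can write $T=\theta+dd^cv$. The function $v$ has bounded Laplacian, so it is $C^1$.

**Lemma 5.** *Let $S$ be a closed positive current of bidimension $(1,1)$ on $X$. Then $[T]\cdot[S]\ge0$. Suppose equality holds, and let $g$ be a locally Lipschitz function on a cover of $X$ with $dg\wedge d^cg\le T$ a.e. Then the current $gS$ on that cover is closed.*

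*Proof.* In a holomorphic chart write $T=dd^cw$ with $w$ continuous. Let a subscript $\varepsilon$ denote convolution in the chart. The positive measures $T_\varepsilon\wedge S=dd^c(w_\varepsilon S)$ converge weakly to
$$dd^c(wS)=\theta\wedge S+dd^c(vS).$$
So the right side is a positive measure on $X$. Its total mass is $[T]\cdot[S]$, which proves the first claim.

If this mass is zero, then $T_\varepsilon\wedge S\to0$ locally. Jensen's inequality gives $dg_\varepsilon\wedge d^cg_\varepsilon\le T_\varepsilon$. For a test 1-form $\zeta$ supported in the chart, the Cauchy–Schwarz inequality for $S$ gives
$$|\langle S,dg_\varepsilon\wedge\zeta\rangle|^2\le C_\zeta\int_{\operatorname{supp}\zeta}T_\varepsilon\wedge S\longrightarrow0.$$
Since $g_\varepsilon\to g$ locally uniformly, $d(gS)=\lim dg_\varepsilon\wedge S=0$. ∎

**Proposition 6.** *Under the hypotheses of Theorem C, some finite sum of the $T_i$ represents a Kähler class.*

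*Proof.* The manifold $X_\rho$ carries no nonzero compactly supported closed positive current of bidimension $(1,1)$. Indeed, under either hypothesis it has an exact Kähler form, and such a current would pair with this form both positively and to zero.

Let $\mathcal S$ be the weakly compact set of closed positive currents $S$ of bidimension $(1,1)$ on $X$ with $\langle S,\omega\rangle=1$. We claim that for each $S\in\mathcal S$ there is an $i$ with $[T_i]\cdot[S]>0$.

Suppose instead that $[T_i]\cdot[S]=0$ for all $i$. Lift $S$ to $X_\rho$ and choose $x_0$ in its support. Put $r_i=d(u_i(\cdot),u_i(x_0))$. By Lemma 4, the common zero set of the $r_i$ has a relatively compact open neighbourhood $W$. Since $\partial W$ is compact, there are indices $i_1,\dots,i_l$ and $\delta>0$ such that
$$r:=r_{i_1}+\dots+r_{i_l}\ge2\delta\quad\text{on }\partial W.$$
Define $g=\max(\delta-r,0)$ on $W$ and $g=0$ elsewhere. This function is Lipschitz, compactly supported and positive at $x_0$. By Lemma 2,
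$$dg\wedge d^cg\le l\,(T_{i_1}+\dots+T_{i_l}).$$
By Lemma 5, $gS$ is a nonzero compactly supported closed positive current on $X_\rho$. This contradiction proves the claim.

The functions $S\mapsto[T_i]\cdot[S]$ are continuous and nonnegative on $\mathcal S$. By compactness, there are a finite sum $T$ of the $T_i$ and an $\varepsilon>0$ with $[T]\cdot[S]\ge\varepsilon$ on $\mathcal S$. So $[T]-\varepsilon[\omega]$ is nonnegative on every closed positive current of bidimension $(1,1)$.

By Demailly–Păun [DP], a real $(1,1)$-class is nef if it is nonnegative on all the currents $[V]\wedge\eta^{p-1}$, where $V$ is an irreducible analytic subset of dimension $p\geq1$ and $\eta$ is a Kähler form. Hence $[T]-\varepsilon[\omega]$ is nef, and $[T]$ is Kähler. ∎

*Proof of Theorem C.* Let $T=\sum_{i\in I}T_i$ be given by Proposition 6. Write $T=\omega'+dd^cv$ with $\omega'$ Kähler and $v\in C^1(X)$. Fix $x_0\in X_\rho$, put $r_i=d(u_i(\cdot),u_i(x_0))$, and set
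$$f=1+\max_X v-v+\tfrac12\sum_{i\in I}r_i^2.$$
By Lemma 2, $dd^cf\ge T-dd^cv=\omega'$. The functions $v$ and $r_i$ have bounded gradients, so $|df|^2\le Cf$. A large constant multiple of $f$ therefore satisfies (1), on $X_\rho$ and on each of its covers. ∎

## 5. Proofs of Theorem A(a) and Corollary D

*Proof of Theorem A(a).* Extend the given representation to an algebraically closed field, and let $\rho$ be its semisimplification. The group $\ker\rho$ is an extension of a unipotent group by an amenable group, so it is amenable.

Since $X$ is a closed aspherical manifold, $G$ is torsion-free. So $\ker\rho$ is either infinite or trivial.

If it is infinite, all $\ell^2$-Betti numbers of $G$ vanish, by the theorem of Cheeger and Gromov on groups with an infinite amenable normal subgroup [CG]. These are the $\ell^2$-Betti numbers of $\widetilde X$.

If it is trivial, then $X_\rho=\widetilde X$ is contractible, so $\omega$ is exact on it. Theorems C and B give the result. ∎

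*Proof of Corollary D.* Let $N$ be the rank of the large representation. Let $G_N$ be the intersection of the kernels of all semisimple representations $G\to\mathrm{GL}_N(\mathbb C)$. Eyssidieux [E2] proved that $\widetilde X/G_N$ is holomorphically convex. By largeness it has no compact analytic subset of positive dimension, so it is Stein.

For $g\in G$, the condition $\tau^{ss}(g)=1$ is Zariski closed in $\tau\in\operatorname{Hom}(G,\mathrm{GL}_N(\mathbb C))$. Indeed, it says that $\operatorname{tr}\tau(gb)=\operatorname{tr}\tau(b)$ for all $b\in G$. Choose a very general point in each of the finitely many irreducible components of this variety. Let $\rho$ be the direct sum of their semisimplifications. Since $G$ is countable, $\ker\rho=G_N$. Now apply Theorems C and B to the cover $\widetilde X$ of $X_\rho$. ∎

## 6. Proofs of Theorem E and Theorem A(b)

We combine hard Lefschetz with the standard determinant bound for torsion in homology (Gabber's lemma; see [So]). For abelian covers, hard Lefschetz has been used in generic vanishing theory in [BSS] and [EK].

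*Proof of Theorem E.* By Poincaré duality we may assume $k<n$. Since $[\Lambda,\omega]=n-k$, every $k$-form satisfies $|\omega\wedge\alpha|\ge|\alpha|$ pointwise.

Choose a closed real 2-form $\eta$ such that $[\omega+\eta]$ is rational and $|\eta\wedge\alpha|\le\frac12|\alpha|$ for all forms $\alpha$. Let $c$ be an integral class representing a positive multiple of $[\omega+\eta]$.

Let $\alpha\ne0$ be a real harmonic $k$-form on a finite cover $X'$. Then $\omega\wedge\alpha$ is harmonic and
$$\langle(\omega+\eta)\wedge\alpha,\ \omega\wedge\alpha\rangle>0.$$
So cup product with $c$ is injective on $H^k(X';\mathbb R)$, for every finite cover $X'$.

Suppose $c$ is divisible by $m$ on $X'$. Modulo torsion, the map
$$c\,\cup:H^k(X';\mathbb Z)\to H^{k+2}(X';\mathbb Z)$$
is an injection of lattices that is divisible by $m$. The cokernel of this lattice map contains $(\mathbb Z/m)^{b_k(X')}$. The cokernel of $c\,\cup$ surjects onto it with finite kernel, and so has at least $m^{b_k(X')}$ torsion elements.

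Let $P\to X$ be the circle bundle with Euler class $c$, and let $P'$ be its pullback to $X'$. By the Gysin sequence, the cokernel of $c\,\cup$ embeds in $H^{k+2}(P';\mathbb Z)$. Hence
$$m^{b_k(X')}\le|\operatorname{tors}H^{k+2}(P';\mathbb Z)|.$$

Fix a triangulation of $P$ with $L$ simplices and lift it to $P'$. The coboundary matrix $C^{k+1}(P')\to C^{k+2}(P')$ has at most $L\deg(X'/X)$ rows, each of Euclidean length $\sqrt{k+3}$. The order of the torsion subgroup of its cokernel is the greatest common divisor of its nonzero minors of largest size. Hadamard's inequality therefore gives
$$|\operatorname{tors}H^{k+2}(P';\mathbb Z)|\le(k+3)^{L\deg(X'/X)/2}.$$
Taking logarithms proves the theorem. ∎

*Proof of Theorem A(b).* Goodness means that $G$ and its profinite completion have the same cohomology with finite coefficients. We use only one consequence: every class in $H^2(G;\mathbb Z/m)=H^2(X;\mathbb Z/m)$ vanishes on a subgroup of finite index. So for each $m$, the class $c$ of Theorem E becomes divisible by $m$ on some finite cover.

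By residual finiteness, there is a descending chain of finite-index normal subgroups $G^{(m)}$ with trivial intersection, such that $c$ is divisible by $m$ on $X_m=\widetilde X/G^{(m)}$. Lück's approximation theorem [Lü] and Theorem E give, for $k\ne n$,
$$b_k^{(2)}(\widetilde X)=\lim_{m\to\infty}\frac{b_k(X_m)}{[G:G^{(m)}]}\le\lim_{m\to\infty}\frac{C}{\log m}=0.\qquad∎$$

Since $\chi$ is multiplicative in finite covers, Theorem E also gives $(-1)^n\chi(X)\ge0$ for aspherical $X$ with good fundamental group, without residual finiteness.

## References

[AS] R. Alperin, P. Shalen, *Linear groups of finite cohomological dimension*, Invent. Math. 66 (1982).

[AMW] D. Arapura, L. Maxim, B. Wang, *Hodge-theoretic variants of the Hopf and Singer conjectures*, arXiv:2310.14131.

[AW] D. Arapura, B. Wang, *Perverse sheaves on varieties with large fundamental groups*, arXiv:2109.07887.

[At] M. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976).

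[BSS] B. Bhatt, C. Schnell, P. Scholze, *Vanishing theorems for perverse sheaves on abelian varieties, revisited*, Selecta Math. 24 (2018).

[CX] J. Cao, F. Xavier, *Kähler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature*, Math. Ann. 319 (2001).

[CG] J. Cheeger, M. Gromov, *$L_2$-cohomology and group cohomology*, Topology 25 (1986).

[Co] K. Corlette, *Flat $G$-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[DJL] M. Davis, T. Januszkiewicz, I. Leary, *The $\ell^2$-cohomology of hyperplane complements*, Groups Geom. Dyn. 1 (2007).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004). We use Corollary 0.3 of arXiv:math/0105176.

[DW1] Y. Deng, B. Wang, *Linear Chern–Hopf–Thurston conjecture*, arXiv:2405.12012.

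[DW2] Y. Deng, B. Wang, *$L^2$-vanishing theorem and a conjecture of Kollár*, arXiv:2409.11399.

[DL] L. Di Cerbo, L. Lombardi, *Singer conjecture for varieties with semismall Albanese map and residually finite fundamental group*, arXiv:2303.06709.

[Do] J. Dodziuk, *De Rham–Hodge theory for $L^2$-cohomology of infinite coverings*, Topology 16 (1977).

[EK] H. Esnault, M. Kerz, *Étale cohomology of rank one $\ell$-adic local systems in positive characteristic*, Selecta Math. 27 (2021).

[E1] P. Eyssidieux, *Kähler hyperbolicity and variations of Hodge structures*, in New Trends in Algebraic Geometry, Cambridge Univ. Press, 1999.

[E2] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

[Gr] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

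[JZ] J. Jost, K. Zuo, *Vanishing theorems for $L^2$-cohomology on infinite coverings of compact Kähler manifolds and applications in algebraic geometry*, Comm. Anal. Geom. 8 (2000).

[KS1] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[KS2] N. Korevaar, R. Schoen, *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. 5 (1997).

[LP] C. Llosa Isenrich, P. Py, *Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices*, arXiv:2204.05788.

[Lü] W. Lück, *Approximating $L^2$-invariants by their finite-dimensional analogues*, Geom. Funct. Anal. 4 (1994).

[Mc] J. McNeal, *$L^2$ harmonic forms on some complete Kähler manifolds*, Math. Ann. 323 (2002).

[OA] OpenAI, *The Singer conjecture in dimension four*, preprint, September 2026, github.com/openai/math.

[Sa] J. Sampson, *Applications of harmonic maps to Kähler geometry*, Contemp. Math. 49 (1986).

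[So] C. Soulé, *Perfect forms and the Vandiver conjecture*, J. Reine Angew. Math. 517 (1999).
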